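\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Square function estimates for surfaces]{Square function and restriction estimates for real and complex surfaces in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the reverse square function estimate in $L^3$, with a loss of $\delta^{-\eps}$, for every smooth surface in $\R^3$ and every holomorphic surface in $\C^3$. No assumption on the curvature is made. We deduce the local restriction estimate for affine surface measure at the critical exponent, and the restriction conjecture, in the full range $q>3$, for non-degenerate holomorphic surfaces in $\C^3$. The proof constructs weights from the quaternionic Monge--Amp\`ere equation and shows that they obey a multilinear restriction estimate.
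\end{abstract}

\maketitle

\section{Introduction}

This paper is about square function estimates for surfaces whose curvature may vanish or be indefinite. The model is the planar inequality of C\'ordoba and Fefferman \cite{Cordoba,Fefferman}. If $\hat F$ is supported within distance $\delta$ of a curved arc, and $\theta$ runs over $\delta^{1/2}\times\delta$ rectangles covering the arc, then
\begin{equation}\label{eq:CF}
\|F\|_{L^4(\R^2)}\lesssim\big\|\big(\sum_\theta|F_\theta|^2\big)^{\frac12}\big\|_{L^4(\R^2)}.
\end{equation}
Schippa \cite{Schippa} proved \eqref{eq:CF}, with rectangles adapted to the curvature, for the curves $(\xi,\xi^k)$. Extending the work of Guth--Wang--Zhang \cite{GWZ}, he also treated the cones over these curves and over the complex parabola. Further estimates at the exponent $4$ can be found in \cite{BBH,CDW,Schippa2,ComplexCone}. Here we pass from curves to surfaces, where the critical exponent is $3$.

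Let $\K\in\{\R,\C\}$ and $\kappa=\dim_\R\K$, and let $\D=[-1,1]^\kappa\subseteq\K$. The Fourier transform on $\K^d$ is taken with respect to the pairing $\Re(x\cdot\xi)$, where $x\cdot\xi=\sum x_a\xi_a$. Let $\phi$ be a $\K$-valued function near $\D^2$ which is smooth if $\K=\R$ and holomorphic if $\K=\C$. Set
\[
\mathcal N_\delta(\phi)=\{(\xi,\tau)\in\D^2\times\K:\ |\tau-\phi(\xi)|\le\delta\}.
\]
For $\theta\subseteq\K^2$ define $F_\theta$ by $\hat F_\theta=1_{\theta\times\K}\hat F$. We call $\theta$ \emph{$\delta$-flat} if
\[
|\phi(\xi')-\phi(\xi)-\nabla\phi(\xi)\cdot(\xi'-\xi)|\le\delta
\]
for all $\xi,\xi'$ in its convex hull. A family of sets has \emph{overlap} $C$ if no point lies in more than $C$ of them. Our first result reads as follows.

\begin{theorem}\label{thm:SF}
For $\eps>0$ there is $C=C(\phi,\eps)$ with the following property. For each $0<\delta\le1/2$ there is a finite family $\Theta_\delta$ of $C\delta$-flat measurable subsets of $\D^2$, with overlap $C$, such that
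\[
\|F\|_{L^p(\K^3)}\lesssim_{\phi,\eps,p}\delta^{-\eps}\big\|\big(\sum_{\theta\in\Theta_\delta}|F_\theta|^2\big)^{\frac12}\big\|_{L^p(\K^3)}
\]
for $2\le p\le3$ and all $F\in L^2(\K^3)$ with $\operatorname{supp}\hat F\subseteq\mathcal N_\delta(\phi)$.
\end{theorem}

The range of $p$ cannot be enlarged, as the real elliptic paraboloid shows. Overlapping flat sets are natural here because the surface may contain two families of lines. They were used for decoupling in $\R^3$ by Guth--Maldague--Oh \cite{GMO}; see also Li--Yang \cite{LiYang} and Demeter--Wu \cite{DW}.

Next we consider the extension operator
\[
Eg(x,t)=\int_{\D^2}e^{i\Re(x\cdot\xi+t\phi(\xi))}g(\xi)\,d\xi,\qquad (x,t)\in\K^2\times\K .
\]
The affine surface measure has density $\mathfrak a=|\det D^2\phi|^{\kappa/4}$.

\begin{theorem}\label{thm:affine}
For $\eps>0$, $R\ge2$ and every ball $B_R\subseteq\K^3$ of radius $R$,
\[
\|E(\mathfrak a f)\|_{L^3(B_R)}\lesssim_{\phi,\eps}R^\eps\|f\|_{L^3(\mathfrak a\,d\xi)}.
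\]
\end{theorem}

\begin{theorem}\label{thm:complex}
Let $\K=\C$ and suppose that $\det D^2\phi$ has no zero in $\D^2$. Then
\[
\|Eg\|_{L^q(\C^3)}\lesssim_{\phi,p,q}\|g\|_{L^p(\D^2)}\qquad\text{for } q>3,\ q>2p'.
\]
\end{theorem}

This is the restriction conjecture for these four-dimensional submanifolds of $\R^6$, apart from the scaling line $q=2p'$. Indeed, $q>3$ is necessary by stationary phase, and $q\ge2p'$ is necessary by Knapp's example. For complex quadrics the range $q>10/3$ was obtained by Bak--Lee--Lee \cite{BLL}; see also \cite{LL}.

\smallskip

In the definite case the corresponding problems were solved recently. OpenAI proved the extension conjecture for positively curved surfaces in $\R^3$ \cite{OAI1} and the local smoothing conjecture in all dimensions \cite{OAI2}; see \cite{Wang} for an exposition. Temur \cite{Temur} deduced square function estimates for light cones and elliptic quadrics. Restriction to the real hyperbolic paraboloid in $\R^3$ is treated in \cite{Hyp}. The argument of \cite{OAI2} pairs a solution of the quaternionic Monge--Amp\`ere equation with a positive current built from the wave, and the construction of this current uses a definite second fundamental form. A complex surface has no definite second fundamental form in any normal direction.

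We take from \cite{OAI2} the idea of adding two real variables to each coordinate and solving a quaternionic Monge--Amp\`ere equation. We use this equation only to construct a weight, and no current is involved. The weight has the following property.

A \emph{box} in $\K^d$ is a set $P=\{x+\sum_{a=1}^d z_av_a: z\in\D^d\}$, where the vectors $v_a\in\K^d$ may be dependent or zero. Let $dz_a$ be normalized Lebesgue measure on $\D$, and let $A\ge1$. A bounded Borel function $W:\K^d\to(0,\infty)$ is \emph{$A$-admissible} if
\begin{equation}\label{eq:adm}
\int_{\D^d}W\big(x+\sum_a z_av_a\big)\prod_a g_a(z_a)\,dz\le A\,\max_a\|g_a\|_\infty\,\inf_PW
\end{equation}
for all boxes $P$ and all probability densities $g_1,\dots,g_d$ on $\D$. The important feature is the maximum on the right: applying a one-dimensional estimate $d$ times would give the product $\prod_a\|g_a\|_\infty$. We show that functions in $L^d$ have admissible majorants, up to logarithmic factors. The theorems above then follow from a weighted $L^2$ estimate.

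\begin{theorem}\label{thm:weighted}
For $\eps>0$ there is $C=C(\phi,\eps)$ with the following property. For each $0<\delta\le1/2$ there is a finite family $\Theta_\delta$ of $C\delta$-flat measurable subsets of $\D^2$, with overlap $C$, such that
\[
\int|\chi F|^2W\le CA^C\delta^{-\eps}\sum_{\theta\in\Theta_\delta}\int|\chi F_\theta|^2W
\]
for all $A$-admissible $W$, all $F\in L^2$ with $\operatorname{supp}\hat F\subseteq\mathcal N_\delta(\phi)$, and all Schwartz functions $\chi$ with $\operatorname{supp}\hat\chi\subseteq B(0,\delta^C)$.
\end{theorem}

The main step is a weighted form of the multilinear restriction estimate of Bennett--Carbery--Tao \cite{BCT}, in which only the mean of the weight at the largest scale appears. It holds in every dimension and uses transversality alone. We insert it into the broad--narrow scheme of Bourgain--Guth \cite{BG}. The narrow part is where we need dimension three: there, the lines on a polynomial graph project to finitely many directions. We do not settle the indefinite case in higher dimensions.

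\medskip

\emph{Outline of the paper.} Section \ref{s:weights} constructs admissible weights. Section \ref{s:multi} contains the weighted multilinear estimate and its application to curves. Theorems \ref{thm:weighted} and \ref{thm:SF} are proved in Section \ref{s:surfaces}, and Theorems \ref{thm:affine} and \ref{thm:complex} in Section \ref{s:restriction}.

\section{Admissible weights}\label{s:weights}

\subsection{Set-up}
Constants denoted by $C$, and those implicit in $\lesssim$, may depend on $\eps$. Constants implicit in an \emph{exponent} $O(1)$ or $O(\eps)$ do not. We write $W(E)=\int_EW$ and $\|F\|_W^2=\int|F|^2W$. Let
\[
\omega_r(x)=r^{-\kappa d}(1+|x|/r)^{-\kappa d-1},\qquad x\in\K^d .
\]
Convolving with a suitable non-negative Schwartz function gives $\tilde\omega_r\sim\omega_r$ with Fourier support in $B(0,1/r)$. For $r\le r'$ we have $\omega_r*\omega_{r'}\sim\omega_{r'}$ and $\omega_r\le(r'/r)^{\kappa d}\omega_{r'}$. If $\operatorname{supp}\hat G$ has bounded diameter, then $|G|^2\lesssim|G|^2*\omega_1$.

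Admissibility is preserved by composition with $\K$-affine maps $\K^{d'}\to\K^d$, $d'\le d$, and by convolution with $\omega_r$. By Jensen's inequality it is preserved by $W\mapsto W^\alpha$, $0<\alpha\le1$. Taking $g_a=1$ in \eqref{eq:adm}, we see that
\begin{equation}\label{eq:A1}
W*\omega_r\lesssim AW,\qquad \frac{W(P)}{|P|}\le A\frac{W(Q)}{|Q|}\quad\text{for boxes } Q\subseteq P \text{ of positive measure}.
\end{equation}

\begin{proposition}\label{prop:majorant}
Let $\Lambda\ge2$ and $d\le r<\infty$. Let $V\ge0$ be supported in $B(0,\Lambda)\subseteq\K^d$, with $\|V\|_r=1$. Then there is a continuous $O(\log\Lambda)$-admissible weight $W$ such that
\[
V*\omega_1\lesssim W\lesssim1,\qquad\|W\|_{L^r(B(0,\Lambda))}\lesssim(\log\Lambda)^3,
\]
and $W(x)\sim W(y)$ for $|x-y|\le1$.
\end{proposition}

Let $\HH=\C\oplus\C j$ be the quaternions. A smooth real function $\Phi$ on a domain in $\HH^d$ is \emph{plurisubharmonic} if it is subharmonic on every line $\lambda\mapsto X+v\lambda$, $\lambda\in\HH$. We write $\operatorname{MA}(\Phi)\ge0$ for the Moore determinant of its quaternionic Hessian. This is homogeneous of degree $d$ in $\Phi$, and it equals $\prod_a\Delta\Phi_a$ if $\Phi=\sum_a\Phi_a(q_a)$. We use two facts for a Euclidean ball $\Omega\subseteq\HH^d$.
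\begin{itemize}
\item[(Q1)] (Alesker \cite{Alesker}.) For positive $f\in C^\infty(\overline\Omega)$ there is a plurisubharmonic $\Phi\in C^\infty(\overline\Omega)$ with $\operatorname{MA}(\Phi)=f$ in $\Omega$ and $\Phi=0$ on $\partial\Omega$.
\item[(Q2)] (Comparison principle \cite{WZ}.) If $\Phi,\Psi\in C^\infty(\overline\Omega)$ are plurisubharmonic and $\Phi\ge\Psi$ on $\partial\Omega$, then $\int_{\{\Phi<\Psi\}}\operatorname{MA}(\Psi)\le\int_{\{\Phi<\Psi\}}\operatorname{MA}(\Phi)$.
\end{itemize}

\subsection{A product inequality}
The next lemma is a quaternionic relative of the product property of extremal functions in complex pluripotential theory; compare \cite{Blocki,EP}.

\begin{lemma}\label{lem:product}
Let $U\ge0$ be smooth near $\{q\in\HH^d:\max_a|q_a|\le40\}$, with $-U$ plurisubharmonic. Let $\mu_1,\dots,\mu_d$ be smooth probability densities on $\HH$, supported in $\{|q|\le2\}$, whose potentials $p_a=\mu_a*|\cdot|^{-2}$ are bounded by $M$. Then
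\[
\int U(q)\prod_a\mu_a(q_a)\,dq\lesssim M\,U(z)\qquad\text{whenever }\max_a|z_a|\le2 .
\]
\end{lemma}

\begin{proof}
Put $c=10^{-3}$. Fix a smooth concave $\gamma$ with $\gamma'=1$ on $(-\infty,0]$ and $\gamma'=0$ on $[c,\infty)$. For $s\ge c$ let $\beta_a=-\gamma''(p_a-s)\ge0$ and
\[
m_a=-\Delta[\gamma(p_a-s)]=\sigma_a+\nu_a,\qquad \sigma_a=\beta_a|\nabla p_a|^2,\quad \nu_a=4\pi^2\gamma'(p_a-s)\mu_a .
\]
These are non-negative functions of $q_a$, supported in $|q_a|\le34$. We claim that
\[
\Psi(s)=\int U\prod_am_a\,dq
\]
is concave. We have $\partial_sm_a=-\operatorname{div}(\beta_a\nabla p_a)$ and $\partial_s^2m_a=\Delta\beta_a$. Let $Y_a=\beta_a\nabla p_a$, regarded as a vector in the $a$-th factor of $\HH^d$. Integration by parts gives
\[
\Psi''=\sum_a\int\Delta_aU\,\beta_a\prod_{b\ne a}m_b+\sum_{a\ne b}\int D^2U(Y_a,Y_b)\prod_{l\ne a,b}m_l .
\]
Right multiplication by $e\in\{i,j,k\}$ is a constant skew-symmetric map of $\R^4$, and $Y_a$ is a compactly supported gradient. Hence $Y_ae$ is divergence free, and $\int D^2U(Y_ae,Y_be)\,dq_a=0$ for $a\neq b$. We may therefore replace $D^2U(Y_a,Y_b)$ by the sum of $D^2U(Y_ae,Y_be)$ over $e\in\{1,i,j,k\}$. Expanding $m_l=\sigma_l+\nu_l$, we find
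\[
\Psi''=\sum_{\emptyset\ne J\subseteq\{1,\dots,d\}}\int I_J\prod_{l\notin J}\nu_l,
\]
where
\[
I_J=\sum_{a\in J}\Delta_aU\,\beta_a\prod_{b\in J\setminus\{a\}}\sigma_b+\sum_{\substack{a,b\in J\\a\ne b}}\sum_eD^2U(Y_ae,Y_be)\prod_{l\in J\setminus\{a,b\}}\sigma_l .
\]
If the gradients $\nabla p_a$, $a\in J$, are non-zero, let $n_a=\nabla p_a/|\nabla p_a|^2$ for $a\in J$ and $n_a=0$ otherwise. Then
\[
I_J=\Big(\prod_{a\in J}\sigma_a\Big)\sum_eD^2U(ne,ne)\le0,
\]
because the last sum is the Laplacian of $U$ along the line with direction $n$. Since $I_J$ is a polynomial in the gradients, the inequality also holds when some of them vanish. This proves the claim.

We have $p_a\ge1/16$ on $\{|q|\le2\}$, so $M\ge2c$. As $\Psi(c)\ge0$, concavity gives $\Psi(M)\le c^{-1}M\Psi(2c)$. At $s=M$ we have $m_a=4\pi^2\mu_a$. At $s=2c$ we have $\nu_a=0$, and $\sigma_a$ is supported in $16\le|q_a|\le34$, where it is bounded. Thus $\Psi(2c)$ is at most a constant times the integral of $U$ over $\{\max_a|q_a-z_a|\le36\}$. This is $O(U(z))$, since $U$ is superharmonic in each variable.
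\end{proof}

\subsection{Construction of majorants}

\begin{proof}[Proof of Proposition \ref{prop:majorant}]
It suffices to prove the following for large integers $\Lambda$.
\begin{itemize}
\item[$(*)$] If $V\ge0$ is constant on unit cubes, supported in $B(0,\Lambda)$, and $\|V\|_d\le1$, then there is an $O(\log\Lambda)$-admissible $W$ with $V\le W\le2$ and $\|W\|_{L^d(B(0,\Lambda))}\lesssim(\log\Lambda)^2$.
\end{itemize}
Indeed, in the general case let $\bar V$ be the average of $V$ over unit cubes. Apply $(*)$ to $\bar V^{r/d}$, with a larger radius, and use the weight $W^{d/r}*\omega_1$ and \eqref{eq:A1}.

\smallskip
\emph{Step 1: reduction to bounded boxes.} Put $\Lambda_1=\Lambda^4$. Suppose that $W_1\ge V$ satisfies \eqref{eq:adm}, with $A=O(\log\Lambda)$, for the boxes contained in $B(0,\Lambda_1)$, and that $\|\min(W_1,1)\|_{L^d(B(0,\Lambda))}\lesssim(\log\Lambda)^2$. Let $h=\min(1,(\Lambda/|x|)^\kappa)$ and
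\[
W=\Lambda^{-\kappa}+\min(W_1+\Lambda^{-\kappa},h),
\]
where the minimum is read as $h$ outside $B(0,\Lambda^2)$. The size bounds in $(*)$ are clear. To check admissibility, consider a box and let $\ell=|v_b|=\max_a|v_a|$.

Suppose that the box misses $B(0,\Lambda^2)$ or that $\ell\ge\Lambda^3$. Then \eqref{eq:adm} follows from $\Lambda^{-\kappa}\le W\le2\Lambda^{-\kappa}+1_{B(0,\Lambda^2)}$ by integrating in $z_b$ first. Otherwise the box lies in $B(0,\Lambda_1)$, and $h$ satisfies \eqref{eq:adm} on it with $A=O(\log\Lambda)$. To see this, note that either $h$ is comparable to a constant on the box, or the box lies in $B(0,C\ell)$ with $\ell\ge\Lambda$. In the latter case $\inf h\gtrsim(\Lambda/\ell)^\kappa$ and $\int h\,dz_b\lesssim(\Lambda/\ell)^\kappa\log\ell$. Finally, \eqref{eq:adm} is preserved by sums and minima.

\smallskip
\emph{Step 2: construction of $W_1$ for $\K=\C$.} Let $\Omega=B(0,100d\Lambda_1)\subseteq\HH^d$. For each unit cube $q\subseteq\C^d$ in the support of $V$, let $\Omega_q\subseteq\HH^d$ be the concentric ball of radius $10d$. Choose a smooth $f>0$ with $\int_\Omega f\lesssim1$ and $f\ge V(q)^d$ on each $\Omega_q$. Let $\Phi$ be given by (Q1), and put $u=-\Phi\ge0$.

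Let $\Psi$ be the multiple of $|X-x_q|^2-(10d)^2$, with $x_q$ the centre of $q$, for which $\operatorname{MA}(\Psi)=V(q)^d/2$. By (Q2) on $\Omega_q$, the open set $\{\Psi<\Phi\}\cap\Omega_q$ is empty. So $u\gtrsim V(q)$ on the unit neighbourhood of $q$ in $\HH^d$.

Let $w$ be the convolution of $u$ with a smooth probability density supported in the unit ball. Then $-w$ is plurisubharmonic. Since $u$ is non-negative and superharmonic,
\begin{equation}\label{eq:harnack}
u(Y)\gtrsim w(X)\ \text{ for }|X-Y|\le2,\qquad w(Y)\sim w(X)\ \text{ for }|X-Y|\le1,
\end{equation}
away from the boundary of $\Omega$. Set $W_1=Cw|_{\C^d}$, so that $W_1\ge V$.

Given a box in $B(0,\Lambda_1)$ and densities $g_a$, apply Lemma \ref{lem:product} to $U(q)=w(x+\sum v_aq_a)$. For $\mu_a$ take the measure $g_a\,dz_a$ on $\D\subseteq\HH$, mollified at scale $t=1/(2d\Lambda_1)$. Its potential satisfies
\[
p_a(q)\lesssim\|g_a\|_\infty\int_\D\frac{dz}{(|q-z|+t)^2}\lesssim\|g_a\|_\infty\log\Lambda .
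\]
By \eqref{eq:harnack} the mollification changes the integral by a bounded factor. This proves \eqref{eq:adm} for the box.

For the norm, write points of $\HH^d$ as $x+yj$ with $x,y\in\C^d$, and let
\[
\psi(x+yj)=\frac1{C\log\Lambda}\sum_a\log(1+|y_a|^2)-1 .
\]
This function is plurisubharmonic, with $-1\le\psi\le0$ on $\Omega$ and $\operatorname{MA}(\psi)\gtrsim(\log\Lambda)^{-d}$ for $|y|\le1$. Let $E_\lambda=\{W_1>\lambda\}\cap B(0,\Lambda)$. By \eqref{eq:harnack} there is $c>0$ such that $\Phi<c\lambda\psi$ for $x\in E_\lambda$, $|y|\le1$. Now (Q2) yields
\[
(\lambda/\log\Lambda)^d|E_\lambda|\lesssim\int_\Omega f\lesssim1 .
\]
Integrating over $\Lambda^{-2}\le\lambda\le1$ gives $\int_{B(0,\Lambda)}\min(W_1,1)^d\lesssim(\log\Lambda)^{d+1}$.

\smallskip
\emph{Step 3: construction of $W_1$ for $\K=\R$.} Apply the complex case of $(*)$, with radius $\Lambda_1^2$, to the function $(2\Lambda_1)^{-1}V(x)1_{[-\Lambda_1,\Lambda_1]^d}(y)$ of $x+iy$. With the resulting weight $W'$ put
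\[
W_1(x)=C\Lambda_1^{1-d}\int_{\R^d}W'(x+iy)(1+|y|/\Lambda_1)^{-3d}\,dy .
\]
Then $W_1\ge V$. The norm bound follows from Jensen's inequality, using $W'\le2$ for $|y|\ge\Lambda_1^2/2$. For a real box in $B(0,\Lambda_1)$, apply \eqref{eq:adm} to $W'$ at the base point $x+iy$, with the densities $g_a(\Re z_a)$, and integrate in $y$. This gives \eqref{eq:adm} for $W_1$, because translations of size $O(\Lambda_1)$ change $(1+|y|/\Lambda_1)^{-3d}$ by a bounded factor.
\end{proof}

\section{A weighted multilinear estimate}\label{s:multi}

\subsection{Splitting a weight along the axes}
Let $L=2^\ell\ge2$ and divide $\D^d$ into congruent small cubes of side $2/L$. An \emph{$a$-fibre} is the union of all small cubes that have given projections to the coordinates $z_b$, $b\ne a$. The next lemma plays the role that the visibility estimate plays in Guth's proof of the multilinear Kakeya inequality \cite{Guth}.

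\begin{lemma}\label{lem:split}
Let $W$ be $A$-admissible and $\eps>0$. Then $\D^d$ can be partitioned into unions of small cubes $E_1,\dots,E_d$ such that, for every $a$ and every $a$-fibre $T$,
\[
\frac{W(E_a\cap T)}{|T|}\lesssim A^CL^\eps\,W(\D^d).
\]
\end{lemma}

\begin{proof}
Normalize Lebesgue measure on $\D^d$ and assume $W(\D^d)=1$. We shall prove the following.

\smallskip
\emph{Claim.} Let $E$ be a non-empty union of small cubes, on each of which $W$ has mean at least $t$. Let $\lambda$ be the least proportion that $E$ occupies in a fibre which it meets. Then $t\lambda\lesssim A^CL^{\eps/2}$.
\smallskip

Granting this, fix a dyadic $t\ge1$ and consider the cubes with mean in $[t,2t)$. By the claim, some fibre meets their union in a proportion $O(A^CL^{\eps/2}/t)$. If it is an $a$-fibre, we put the cubes of this intersection into $E_a$, remove them, and repeat. Each fibre is used at most once for each of the $O(\ell)$ values of $t$. Cubes with mean less than $1$ are put into $E_1$. This gives the lemma.

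To prove the claim, consider $k\in\{0,\dots,\ell\}^d$ and the partition obtained by subdividing the $a$-th factor dyadically $k_a$ times. Let $u_k$ and $W_k$ be the averages of $u=1_E/|E|$ and of $W$ over its cells. For $k\le k'$ let $k^a$ be $k$ with its $a$-th entry replaced by $k'_a$. On each $k$-cell meeting $E$, the function $g_a=u_{k^a}/u_k$ is a probability density in the variable $z_a$. With $k''$ arbitrary, consider
\[
\frac{u_k}{u_{k'}},\qquad\frac{u_k\,u_{k''}}{u_{k\vee k''}\,u_{k\wedge k''}},\qquad\frac{W_{k'}}{W_k}\cdot\frac{u_k\prod_ag_a}{u_{k'}\max(1,g_1,\dots,g_d)} .
\]
Their means over $E$ are at most $1$, $1$ and $O(A\ell)$, respectively. For the second function, use that $u_k$ and $u_{k''}$ depend on different variables within each $k\wedge k''$-cell. For the third, split according to the dyadic size $G$ of the maximum and apply \eqref{eq:adm} on each $k$-cell, noting that $g_a1_{\{g_a\le G\}}$ is majorized by a probability density bounded by $2G$.

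There are $O(\ell^{2d})$ such functions. So there is a point of $E$ at which all of them are at most $2^\sigma$, where $1\le\sigma\lesssim\log(2A\ell)$. At this point put $h(k)=\log_2u_k$ and $w(k)=\log_2W_k$. Let $D_a(s)$ be the value of $h$ when $k_a=s$ and all other entries equal $\ell$. The first two bounds imply
\begin{equation}\label{eq:incr}
-\sigma\le h(k^a)-h(k)\le D_a(k'_a)-D_a(k_a)+\sigma,
\end{equation}
and the third reads
\begin{equation}\label{eq:onestep}
\begin{split}
w(k')-w(k)\le{}&\max_a\big(h(k^a)-h(k)\big)_++\sigma\\
&+\Big[h(k')-h(k)-\sum_a\big(h(k^a)-h(k)\big)\Big].
\end{split}
\end{equation}
With $\Gamma=\log_2(1/\lambda)\le2\ell$ we also have $D_a(\ell)-D_a(0)\le\Gamma$ and $D_a(s+1)-D_a(s)\le2$.

We now refine all variables simultaneously, at speeds which balance the terms in the maximum. Let $m$ be a large integer and $N=m^2$. Put $k_a(j)=0$ for $j\le0$ and $k_a(j)=\ell$ for $j\ge N$. For $0<j<N$ let $k_a(j)$ be the least $s$ with $D_a(s)-D_a(0)\ge j\Gamma/N$, or $\ell$ if there is none. Then $k_a$ is non-decreasing and
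\[
D_a(k_a(j+1))-D_a(k_a(j))\le\Gamma/N+2 .
\]
For $\mathbf j\in\Z^d$ let $H(\mathbf j)=h(k_1(j_1),\dots,k_d(j_d))$. By \eqref{eq:incr}, the forward differences satisfy $|\partial_aH|\le\beta:=\Gamma/N+2+\sigma$.

Sum \eqref{eq:onestep} along the path $\mathbf j=(i,\dots,i)-\mathbf o$, $0\le i\le N+m$, and average over $\mathbf o\in\{0,\dots,m-1\}^d$. Each path runs from $k=0$ to $k=(\ell,\dots,\ell)$. The square bracket equals
\[
\sum_a\big(\partial_aH(\mathbf j+e_1+\dots+e_{a-1})-\partial_aH(\mathbf j)\big).
\]
Translation by $e_1+\dots+e_{a-1}$ changes at most a proportion $d/m$ of the set of offsets. So the average of the bracket over $\mathbf o$ is at most $2d^2\beta/m$. Since $w(0)=0$, we obtain
\[
\log_2t\le(N+m)\big(\beta+\sigma+2d^2\beta/m\big)\le\Gamma+O(\ell/m)+O_m(\sigma).
\]
The claim follows on taking $m$ large in terms of $\eps$.
\end{proof}

\subsection{The broad estimate}
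Let $d=n+1$, let $\eps>0$ be small, and let $R$ be large. Let $L$ be the power of two with $L\le R^\eps<2L$, and put $\nu=L^{-\eps}$. Let $\phi$ be $C^2$, and holomorphic if $\K=\C$, on a bounded convex set $\Omega\subseteq\K^n$, with bounded first and second derivatives.

\begin{proposition}\label{prop:broad}
Let $\Theta$ be an index set with $\#\Theta\lesssim L^{O(1)}$. For $\theta\in\Theta$ let $\xi_\theta\in\Omega$, and let $F_\theta=\sum_iG_{\theta,i}$ be a finite sum of $L^2$ functions with Fourier supports in
\[
\{(\xi,\tau):\ \xi\in\Omega,\ |\xi-\xi_\theta|\lesssim L^{-1},\ |\tau-\phi(\xi)|\lesssim R^{-1}\}.
\]
Suppose that, for fixed $\theta$, each of these supports lies within distance $1/R$ of only $O(1)$ others. Then for every dyadic cube $Q\subseteq\K^d$ of side $L$ there is $\Theta(Q)\subseteq\Theta$ such that:
\begin{enumerate}
\item the points $\nabla\phi(\xi_\theta)$, $\theta\notin\Theta(Q)$, lie within distance $\nu$ of a union of $(\log R)^C$ affine hyperplanes of $\K^n$;
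\item for every $A$-admissible $W$,
\[
\sum_Q\int_Q\Big(\sum_{\theta\in\Theta(Q)}|F_\theta|\Big)^2W\lesssim A^CR^{O(\eps)}\sum_{\theta,i}\|G_{\theta,i}\|_W^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r_j=L^j$ for $1\le j\le J$, where $L^J\le R<L^{J+1}$, so that $J\lesssim1$. The function $\rho_{\theta,j}=|F_\theta|^2*\tilde\omega_{r_j}$ is comparable to a constant on each ball of radius $r_j$. Fix a dyadic cube $Q^*$ of side $r_J$ and let $m=\sum_\theta\sup_{Q^*}\rho_{\theta,J}$, which we may assume positive. For dyadic $Q\subseteq Q^*$ of side $r_j$ put
\[
M_\theta(Q)=m+\sup_Q\rho_{\theta,j},\qquad\text{so that}\qquad m\le M_\theta(Q)\lesssim R^{\kappa d}m .
\]
The \emph{profile} of $\theta$ at a cube $Q$ of side $L$ is the list of the numbers $\lfloor\log_2(M_\theta(Q')/m)\rfloor$, where $Q'$ runs over the $J$ cubes of sides $r_1,\dots,r_J$ containing $Q$. There are at most $(\log R)^C$ profiles.

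Let $v_\theta=(-\nabla\phi(\xi_\theta),1)$. Call $(\theta_1,\dots,\theta_d)$ \emph{transversal} if $|\det(v_{\theta_1},\dots,v_{\theta_d})|\ge\nu^n$. Let $\Theta(Q)$ consist of those $\theta$ which belong to a transversal tuple with a common profile at $Q$. Suppose that the gradients belonging to one profile do not lie within $\nu$ of a hyperplane. Then any index with this profile can be completed to a transversal tuple, by choosing each new gradient at distance at least $\nu$ from the affine span of the previous ones. This proves (1).

For (2), fix a transversal tuple. We claim that every cube $Q'\subseteq Q^*$ of side $r_{j+1}$ satisfies
\begin{equation}\label{eq:scale}
\sum_{Q\subseteq Q'}W(Q)\min_aM_{\theta_a}(Q)\lesssim A^CL^{O(\eps)}\,W(Q')\max_aM_{\theta_a}(Q'),
\end{equation}
where $Q$ runs over the dyadic cubes of side $r_j$.

Let $x_0$ be the centre of $Q'$ and $s=C\nu^{-n}r_{j+1}$. The box $P=\{x_0+s\sum z_av_{\theta_a}:z\in\D^d\}$ contains $Q'$. Apply Lemma \ref{lem:split} in the coordinates $z$, with cells of diameter comparable to $r_j$. Let
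\[
\rho_a^*(x)=\sup_{|z|\le3s}\rho_{\theta_a,j}(x+zv_{\theta_a}).
\]
On an $a$-fibre $T$ we have $\sup_T\rho_{\theta_a,j}\lesssim\inf_T\rho_a^*$. Hence the left side of \eqref{eq:scale} is at most a constant times
\begin{equation}\label{eq:aftersplit}
\sum_a\int_{E_a}W\,(m+\rho_{\theta_a,j})\lesssim A^CL^{O(\eps)}\frac{W(P)}{|P|}\sum_a\int_P(m+\rho_a^*).
\end{equation}
A point $\zeta$ in the Fourier support of $\rho_{\theta,j}$ has length at most $1/r_j$ and is a difference of two points of $\operatorname{supp}\hat F_\theta$. Therefore
\[
|\zeta\cdot v_\theta|\lesssim(Lr_j)^{-1}+R^{-1}\lesssim r_{j+1}^{-1}.
\]
So $z\mapsto\rho_{\theta,j}(x+zv_\theta)$ has frequencies $O(1/r_{j+1})$, and the reproducing formula gives
\[
\rho_a^*(x)\lesssim\nu^{-O(1)}r_{j+1}^{-\kappa}\int_\K\rho_{\theta_a,j}(x+zv_{\theta_a})(1+|z|/r_{j+1})^{-10d}\,dz .
\]
Averaging over $P$, we find that the mean of $\rho_a^*$ on $P$ is $O(\nu^{-O(1)}\rho_{\theta_a,j+1}(x_0))$. By \eqref{eq:A1}, $W(P)\lesssim A\nu^{-O(1)}W(Q')$. Inserting both bounds into \eqref{eq:aftersplit} proves \eqref{eq:scale}.

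Let $X_j$ be the sum of $W(Q)\min_aM_{\theta_a}(Q)$ over those $Q\subseteq Q^*$ of side $r_j$ for which the numbers $M_{\theta_1},\dots,M_{\theta_d}$ agree up to a factor $2$ on $Q$ and on all its ancestors of sides $r_{j+1},\dots,r_J$. On these ancestors the maximum in \eqref{eq:scale} is at most twice the minimum. Hence $X_j\lesssim A^CL^{O(\eps)}X_{j+1}$, and so
\[
X_1\lesssim A^CR^{O(\eps)}W(Q^*)\,m .
\]
On a cube $Q$ of side $L$ we have $|F_\theta|^2\lesssim L^{\kappa d}M_\theta(Q)$. We apply Cauchy--Schwarz in $\theta$, sum over the $L^{O(1)}$ tuples, and sum over $Q^*$. This bounds the left side of (2) by
\[
A^CR^{O(\eps)}\sum_\theta\int|F_\theta|^2\,(W*\tilde\omega_R).
\]
The weight $W*\tilde\omega_R$ has Fourier support in $B(0,1/R)$. So each $G_{\theta,i}$ is orthogonal, with respect to this weight, to all but $O(1)$ of the functions $G_{\theta,i'}$. Now (2) follows from \eqref{eq:A1}.
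\end{proof}

\subsection{Curves}

\begin{lemma}\label{lem:curve}
Let $0<\rho\le r$ and $b\in\K\setminus\{0\}$. Let $\psi$ be $C^2$, and holomorphic if $\K=\C$, on $\{|s-s_0|\le2r\}\subseteq\K$, with $|\psi''-b|\le|b|/10$. Let $s_i$ be $\rho$-separated points with $|s_i-s_0|\le r$. Suppose that $G_i\in L^2(\K^2)$ has Fourier support in
\[
\{(s,y):\ |s-s_i|\le\rho,\ |y-\psi(s)|\le|b|\rho^2\}.
\]
Then, for every $\eps>0$ and every $A$-admissible $W$,
\[
\Big\|\sum_iG_i\Big\|_W^2\lesssim A^C(r/\rho)^\eps\sum_i\|G_i\|_W^2 .
\]
The same holds on $\K^3$ if a fixed surjective linear map $\K^3\to\K^2$ sends the Fourier supports into these sets.
\end{lemma}

\begin{proof}
By affine invariance we may assume $r=b=1$, $s_0=0$ and $\psi(0)=\psi'(0)=0$. Put $R=\rho^{-2}$. For a dyadic cube $I\subseteq\K$ let $G_I=\sum_{s_i\in I}G_i$. Apply Proposition \ref{prop:broad} to the functions $G_I$ with $I$ of side $1/L$. Since $\psi'$ is bi-Lipschitz, the cubes not in $\Theta(Q)$ are contained in $O((\log R)^C)$ dyadic cubes of side comparable to $\nu$. Applying Cauchy--Schwarz on each $Q$ and summing, we obtain
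\[
\Big\|\sum_iG_i\Big\|_W^2\lesssim(\log R)^C\sum_{I\text{ of side }\sim\nu}\|G_I\|_W^2+A^CR^{O(\eps)}\sum_i\|G_i\|_W^2 .
\]
Each $G_I$ satisfies the hypotheses with $R$ replaced by $O(\nu^2R)\le R^{1-\eps^2}$. After a bounded number of iterations the parameter is below $R^\eps$, and Cauchy--Schwarz finishes the proof, with $O(\eps)$ in place of $\eps$. For the last assertion, choose coordinates in which the map forgets the third variable, and apply the result for each fixed $x_3$.
\end{proof}

\section{Square function estimates for surfaces}\label{s:surfaces}

\subsection{Set-up}
For a box $B\subseteq\K^2$ let $\|\phi\|_B$ be the distance, in the supremum norm on $B$, from $\phi$ to the affine functions. We first carry out one step of the decomposition for polynomials.

\begin{proposition}\label{prop:step}
For $D\ge2$ and $\eps>0$ there are $c,C>0$ with the following property. Let $R\ge C$, and let $\phi$ be a polynomial of degree at most $D$ with $\sup_{\D^2}|\phi|=\|\phi\|_{\D^2}=1$. Then there is a finite family $\mathcal S$ of measurable subsets of $\D^2$, with overlap $C$, and there are numbers $R^c\le K_S\le R$, such that:
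\begin{enumerate}
\item each $S\in\mathcal S$ lies in a box $B_S\subseteq B(0,C)$ which contains a ball of radius $1/R$ and satisfies $\|\phi\|_{B_S}\le C/K_S$;
\item for $A$-admissible $W$, for $F\in L^2$ with $\operatorname{supp}\hat F\subseteq\mathcal N_{1/R}(\phi)$, and for Schwartz $\chi$ with $\operatorname{supp}\hat\chi\subseteq B(0,1/R)$,
\[
\|\chi F\|_W^2\le CA^C\sum_{S\in\mathcal S}K_S^\eps\|\chi F_S\|_W^2 .
\]
\end{enumerate}
\end{proposition}

In the proof all constants may depend on $D$, and $\eps$ is small in terms of $D$. It suffices to obtain the exponent $O(\eps)$. We abbreviate $\chi F_S$ to $F_S$. The factor $\chi$ enlarges Fourier supports by $1/R$, which is harmless at every step.

Call $Z\subseteq\D^2$ \emph{$K$-reducible} if there is a family of subsets of $Z$ with bounded overlap, satisfying (1) with $K\le K_S\le R$, such that
\[
\|F_Z\|_W^2\lesssim A^C\sum_SK_S^{O(\eps)}\|F_S\|_W^2 .
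\]
The family must not depend on $F$, $\chi$ or $W$. Measurable subsets of $K$-reducible sets are $K$-reducible. So are unions of $O(K^{O(\eps)})$ of them: make the sets disjoint and use Cauchy--Schwarz.

Let $H=\det D^2\phi$. We shall prove the following.

\begin{lemma}\label{lem:three}
There is $M=M(D,\eps)$ such that, for fixed $0<c\le1/M$, for $K=R^c$ and $K_0=K^\eps$, and for large $R$:
\begin{enumerate}
\item[(a)] if $P$ is a polynomial with bounded degree and coefficients, then the set $\{|P|\le K^{-M},\ |\nabla P|\ge K_0^{-1}\}\cap\D^2$ is $K$-reducible;
\item[(b)] if the coefficients of $H$ are $O(K^{-M})$, then $\D^2$ is $K$-reducible;
\item[(c)] the set $\{|H|\ge K_0^{-1}\}\cap\D^2$ is $K$-reducible.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $c_0=1/M$ and $c_j=\eps c_{j-1}/M$. For $\xi\in\D^2$ let $j\le2D$ be least such that some derivative of $H$ of order $j$ has modulus at least $R^{-\eps c_j}$ at $\xi$. The points with $j=0$ are covered by (c). Those with a given $j\ge1$ are covered by (a), with $c=c_j$ and with $P$ running over the derivatives of $H$ of order $j-1$. If there is a point with no such $j$, then (b) applies with $c=c_{2D+1}$.
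\end{proof}

We record two elementary facts from complex analysis. If $\K=\R$, they are applied to the complexifications of our polynomials.

\smallskip
(I) Let $P(s,z)$ be a polynomial with bounded degree and coefficients. Let $\gamma$ be small, and suppose that $|P|\le\gamma^3$ and $|\partial_zP|\gtrsim\gamma$ at a point $(s_0,z_0)$ in a bounded set. By the implicit function theorem there is a holomorphic $\zeta$ on $\{|s-s_0|\le\gamma^3\}$ with
\[
P(s,\zeta(s))=0,\qquad|\zeta-z_0|\lesssim\gamma^2,\qquad|\zeta'|\lesssim\gamma^{-1}.
\]
Moreover, $|z-\zeta(s)|\lesssim|P(s,z)|/\gamma$ for $|z-z_0|\le\gamma^2$. If the data are real, then $\zeta$ is real on the real axis.

\smallskip
(II) Let $h$ be holomorphic on a disc of radius comparable to $K_0^{-3}$, and let $\Delta$ be a concentric disc of radius $O(K_0^{-4})$. Suppose that $|h|\le\eta$ at $N$ points of $\Delta$ which are $1/K$-separated. Lagrange interpolation with Hermite's remainder formula gives
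\[
\sup_\Delta|h|\lesssim_N\eta K^N+K_0^{-N}\sup|h| .
\]

\subsection{The degenerate region}

\begin{proof}[Proof of Lemma \ref{lem:three} (a)]
It suffices to treat the part $Z$ of the set in a cube of side $K_0^{-4}$. By (I), after possibly exchanging the variables,
\[
|\xi_2-\psi_1(\xi_1)|\lesssim K_0K^{-M}\quad\text{on } Z,
\]
where $\psi_1$ is holomorphic and bounded on a disc of radius $K_0^{-3}$. Put $\psi_2(s)=\phi(s,\psi_1(s))$. Then $|\tau-\psi_2(\xi_1)|\lesssim K_0K^{-M}$ on the Fourier support of $F_Z$. On the disc of half the radius, $h=(\psi_1'',\psi_2'')$ and $h'$ are $O(K_0^9)$. Choose $N$ with $K_0^{9-N}\le K^{-1}$, and put $\eta=K^{-N-1}$.

Suppose that $|h|\le\eta$ at $N$ points of the $\xi_1$-projection of $Z$ which are $1/K$-separated. By (II), $\psi_1$ and $\psi_2$ are affine up to $O(1/K)$ on a disc of radius $CK_0^{-4}$ containing this projection. So $Z$ lies in a single box $B$ with $\|\phi\|_B\lesssim1/K$.

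Otherwise, the part of $Z$ where $|h(\xi_1)|\le\eta$ is covered by $N$ cubes of side $O(K_0/K)$, on which $\|\phi\|\lesssim1/K$. We cut the rest of $Z$ into $\eta^{-O(1)}$ parts, lying over discs of radius $\eta^2$ in the variable $\xi_1$. On the double of each disc, one of the $\psi_i''$ is within $|b|/10$ of a constant $b$ with $|b|\gtrsim\eta$. Let $\rho=\eta^{1/\eps}$, and take $M$ so large that $K_0K^{-M}\le\eta^2\rho^2$. We divide each part further according to cubes of side $\rho$ in $\xi_1$. Lemma \ref{lem:curve} applies to $O(1)$ separated subfamilies of these pieces, with the projection to $(\xi_1,\xi_2)$ or to $(\xi_1,\tau)$. The pieces have diameter $O(K_0\rho)$, so each part is $\rho^{-1}$-reducible. Since $\eta^{-O(1)}=\rho^{-O(\eps)}$, so is their union.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:three} (b)]
First we recall why $H\equiv0$ implies $\partial_u\nabla\phi\equiv0$ for some unit vector $u$. Near a point where $D^2\phi\ne0$ we have, say, $\partial_2\phi=\gamma(\partial_1\phi)$. The level curves of $\nabla\phi$ have tangent $(-\gamma'(\partial_1\phi),1)$, so they are lines on which $\phi$ is affine. Their directions are zeros of the top homogeneous part of $\phi$. Hence the direction is locally constant, and the assertion follows.

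By the {\L}ojasiewicz inequality on the space of polynomials with bounded coefficients, there is $\alpha=\alpha(D)>0$ such that, under the hypothesis of (b), $\partial_u\nabla\phi=O(K^{-\alpha M})$ for some $u$. In orthonormal coordinates $\xi=su'+zu$ this means
\[
\phi=\psi(s)+c'z+O(K^{-\alpha M})
\]
on bounded sets, with a constant $c'$ and a polynomial $\psi$. By our normalization the largest coefficient of $\psi''$ is comparable to $1$. So $|\psi''|\ge\eta:=K^{-D}$ outside at most $D$ discs of radius $1/K$. The strips over these discs lie in boxes with $\|\phi\|\lesssim1/K$. We treat the rest as in the last paragraph of the proof of (a), with the projection to $(s,\tau-c'z)$. The resulting pieces are strips of width $\rho$, on which $\|\phi\|\lesssim\rho$ if $M$ is large.
\end{proof}

\subsection{The non-degenerate region}

\begin{proof}[Proof of Lemma \ref{lem:three} (c)]
It suffices to treat a cube $\square\subseteq\D^2$ of side comparable to $K_0^{-4}$ such that $|H|\gtrsim1/K_0$ on its $K_0^{-2}$-neighbourhood. Define
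\begin{gather*}
K_i=K_{i-1}^{1/\eps}\quad(1\le i\le D+1),\qquad w=K_{D+1}^{-1},\qquad\beta=w^{D^2+1}.
\end{gather*}
Thus $K_1=K$. Choose $N$ with $K_0^{-N}\le\beta^2$, and put
\[
\eta=\beta^2K^{-N},\qquad\rho=\eta^{1/\eps},\qquad K_{D+2}=\rho^{-1}.
\]
These are all fixed powers of $K$. If $M$ is large, the parameters of Proposition \ref{prop:broad} satisfy $L^{-1}\le\nu\le\rho^2$.

\smallskip
\emph{Step 1: the partitions.} Let $|u|=1$ and $|\xi_0|\le10$. Call the line $\xi_0+\K u$ \emph{straight} if $|\partial_u^2\phi(\xi_0+zu)|\le\beta$ for $|z|\le1$. Write $u\wedge u'=u_1u'_2-u_2u'_1$.

There cannot be $D+1$ straight lines whose directions satisfy $|u\wedge u'|\ge w$ pairwise. To see this, let $\phi_k$ be the homogeneous part of $\phi$ of degree $k\ge2$, and let $|\phi_k|$ be its largest coefficient in modulus. The coefficient of $z^k$ in $\phi(\xi_0+zu)$ is $O(\beta)$, and it equals $\phi_k(u)+O(\max_{l>k}|\phi_l|)$. Lagrange interpolation in the $D+1$ directions gives
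\[
|\phi_k|\lesssim w^{-D}\big(\beta+\max_{l>k}|\phi_l|\big).
\]
By descending induction, $|\phi_k|\lesssim\beta w^{-D^2}=w$ for all $k\ge2$. This contradicts $\|\phi\|_{\D^2}=1$.

Hence there are unit vectors $u^{(2)},\dots,u^{(D+1)}$ such that the direction of each straight line satisfies $|u\wedge u^{(i)}|<w$ for some $i$. We define partitions of $\square$ as follows.
\begin{itemize}
\item $\mathcal P_1$, $\mathcal P_{D+2}$ and $\mathcal P_{D+3}$ are given by grids of cubes of sides $1/K_1$, $\rho$ and $1/L$.
\item For $2\le i\le D+1$, $\mathcal P_i$ consists of the strips on which $\xi\wedge u^{(i)}$ lies in a cube of a grid of side $1/K_i$.
\end{itemize}
Let $\mathcal Q_i$ be the common refinement of $\mathcal P_1,\dots,\mathcal P_i$. For $i\le D+2$, each member of $\mathcal P_i$ contains $O(K_i^{O(\eps)})$ cells of $\mathcal Q_i$.

We call a strip in $\mathcal P_i$ \emph{straight} if it lies within $O(1/K_i)$ of a straight line. Such a strip is contained in a box with $\|\phi\|\lesssim1/K_i$.

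\smallskip
\emph{Step 2: covering a narrow set.} Let $|u|=1$ and $c'\in\K$, and consider
\[
Z=\{\xi\in\square:|\partial_u\phi(\xi)-c'|\le C\nu\},\qquad Z'=Z\cap\{|\partial_u^2\phi|\ge\eta\}.
\]
Use orthonormal coordinates $\xi=su'+zu$, in which $|H|=|\phi_{ss}\phi_{zz}-\phi_{sz}^2|$. We claim that $Z\setminus Z'$ is covered either by $O(K^{O(\eps)})$ cubes of $\mathcal P_1$, or by $O(1)$ straight strips.

Suppose that $(s_0,z_0)\in Z\setminus Z'$. Then $|\phi_{sz}|\gtrsim1/K_0$ at this point. By (I), the equation $\phi_z=c'$ has a solution $s=\sigma(z)$ for $|z-z_0|\le K_0^{-3}$, and $|s-\sigma(z)|\lesssim K_0\nu$ on $Z$. The function $h(z)=\phi_{zz}(\sigma(z),z)$ is bounded, and $|h|\le2\eta$ on the $z$-projection of $Z\setminus Z'$. If this projection has no $N$ points which are $1/K$-separated, the first alternative holds.

Otherwise (II) gives $|h|\lesssim\beta^2$ for $|z-z_0|\le CK_0^{-4}$. On this disc $\sigma'=-\phi_{zz}/\phi_{sz}=O(K_0\beta^2)$. So $Z$ lies within $O(K_0\beta^2)$ of the line $s=\sigma(z_0)$, and $|\phi_{zz}|\lesssim K_0\beta^2$ on this line for $|z-z_0|\le K_0^{-4}$. Since $\phi_{zz}$ is a polynomial and $K_0^{4D+1}\beta\ll1$, the line is straight. This gives the second alternative.

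\smallskip
\emph{Step 3: decoupling along $Z'$.} For each dyadic cube $Q\subseteq\K^3$ of side $L$, choose $b_Q$ with $|b_Q|\ge1$ on $Q$ and Fourier support in $B(0,1/L)$, such that $\sum_Q|b_Q|^2\lesssim1$. Let $\mathcal U$ be any set of cells of $\mathcal Q_{D+2}$ which meet $Z'$. We claim that
\begin{equation}\label{eq:narrow}
\int_Q\Big|\sum_{S\in\mathcal U}F_S\Big|^2W\lesssim A^C\rho^{-O(\eps)}\sum_{S\in\mathcal U}\|b_QF_S\|_W^2 .
\end{equation}
At a cost $\eta^{-O(1)}=\rho^{-O(\eps)}$ we may assume that the cells lie within $\eta^4$ of a point $(s_0,z_0)\in Z'$. By (I), we can solve $\phi_z=c'$ by $z=\zeta(s)$ for $|s-s_0|\le\eta^3$. Put
\[
\psi(s)=\phi(s,\zeta(s))-c'\zeta(s),\qquad\text{so that}\qquad\psi''=\frac{\phi_{ss}\phi_{zz}-\phi_{sz}^2}{\phi_{zz}}(s,\zeta(s)).
\]
The curve stays within $O(\eta^2)$ of $(s_0,z_0)$. Hence $|\psi''-b|\le|b|/10$ for a constant $b$ with $|b|\gtrsim1/K_0$. On the cells of $\mathcal U$ we have $|z-\zeta(s)|\lesssim\rho/\eta$, and therefore
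\[
|\phi(s,z)-c'z-\psi(s)|\lesssim\rho^2/\eta^2 .
\]
So the map $(s,z,\tau)\mapsto(s,\tau-c'z)$ sends the Fourier supports of the $b_QF_S$ into sets as in Lemma \ref{lem:curve}, with $\rho/\eta^2$ in place of $\rho$. Each disc of radius $\rho/\eta^2$ in the variable $s$ meets the projections of $\eta^{-O(1)}$ cells. We split $\mathcal U$ into $\eta^{-O(1)}$ separated families and apply that lemma. This proves \eqref{eq:narrow}.

\smallskip
\emph{Step 4: summation.} Apply Proposition \ref{prop:broad} with $\Theta=\mathcal Q_{D+3}$. We take $G_{\theta,i}=F_{\theta\cap q_i}$, where the $q_i$ form a grid of cubes of side $R^{-1/2}$. Fix $Q$. The cells not in $\Theta(Q)$ lie in $(\log R)^C$ sets $Z$ of the form considered in Step 2.

For $i\le D+1$, mark the cells of $\mathcal Q_i$ which lie in the cubes or strips of $\mathcal P_i$ that Step 2 provides for these sets. Mark also the cells of $\mathcal Q_{D+2}$ which meet one of the sets $Z'$. Let $\mathcal U_i$ consist of the marked cells of $\mathcal Q_i$ which are not contained in a marked cell of smaller index. The partitions $\mathcal Q_i$ are nested. So the members of $\mathcal U_1,\dots,\mathcal U_{D+2}$ are disjoint, and the rest of $\square$ is a union of cells of $\Theta(Q)$.

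For $i\le D+1$ we have $\#\mathcal U_i\lesssim K_i^{O(\eps)}$, the logarithms being absorbed, and we use Cauchy--Schwarz. For $\mathcal U_{D+2}$ we use \eqref{eq:narrow}, once for each set $Z'$. This gives
\begin{align*}
\int_Q|F_\square|^2W\lesssim{}&\sum_{i\le D+1}K_i^{O(\eps)}\sum_{S\in\mathcal U_i}\int_Q|F_S|^2W\\
&+A^CK_{D+2}^{O(\eps)}\sum_{S\in\mathcal Q_{D+2}}\|b_QF_S\|_W^2+\int_Q\Big(\sum_{\theta\in\Theta(Q)}|F_\theta|\Big)^2W .
\end{align*}
Now sum over $Q$ and use Proposition \ref{prop:broad} (2). We find that $\square$ is $K$-reducible by means of the following family:
\begin{itemize}
\item the cells of $\mathcal Q_1$ and $\mathcal Q_{D+2}$, with $K_S=K_1$ and $K_S=K_{D+2}$;
\item the cells of $\mathcal Q_i$ in straight strips of $\mathcal P_i$, with $K_S=K_i$, for $2\le i\le D+1$;
\item the sets $\theta\cap q_i$, with $K_S=R$.
\end{itemize}
This family has overlap $D+3$ and does not depend on $F$, $\chi$ or $W$.
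\end{proof}

\subsection{Induction-on-scales}

\begin{proof}[Proof of Theorem \ref{thm:weighted}]
We may assume that $\delta$ is small, and it suffices to obtain the loss $\delta^{-O(\eps)}$. Divide $\D^2$ into cubes $\square$ of side comparable to $\delta^\eps$, and use Cauchy--Schwarz. On $\square$, the function $\phi$ differs by $O(\delta)$ in $C^1$ from a Taylor polynomial $\phi_\square$ of degree $D=\lceil1/\eps\rceil$. Thus $|\tau-\phi_\square(\xi)|\le\delta':=C\delta$ on the Fourier support of $F_\square$.

We decompose recursively, starting from $S=B=\square$. Given a set $S$ contained in a box $B$, put $R=\|\phi_\square\|_B/\delta'$.

If $R>\delta^{-\eps}$, make an affine change of the frequency variables which sends $B$ to $\D^2$ and normalizes $\phi_\square$. This preserves the admissibility of $W$. Apply Proposition \ref{prop:step} to $F_S$ and intersect the resulting sets with $S$. For a new set $S'$, with its box $B_{S'}$, the parameter is $O(R/K_{S'})\le R^{1-c/2}$.

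If $R\le\delta^{-\eps}$, cut $B$ into $\delta^{-O(\eps)}$ congruent boxes on which $\|\phi_\square\|\lesssim\delta$, use Cauchy--Schwarz, and stop.

The recursion has bounded depth, and the product of the numbers $K_{S'}$ along each branch is $O(1/\delta)$. So the total loss is $CA^C\delta^{-O(\eps)}$, and the final sets have bounded overlap. By Proposition \ref{prop:step} (1), all changes of variables have norm at most $\delta^{-C}$. The condition on $\hat\chi$ is therefore met at every step.

Each final set lies in $B\cap\square$ for a box $B$ with $\|\phi_\square\|_B\lesssim\delta$. By the equivalence of norms on polynomials of degree at most $D$, the box $B$ is $O(\delta)$-flat for $\phi_\square$. Hence $B\cap\square$ is $O(\delta)$-flat for $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SF}]
Let $\Lambda=\delta^{-C}$, with $C$ as in Theorem \ref{thm:weighted}. Let $\chi$ be a dilate by $\Lambda$ of a fixed Schwartz function, with $|\chi|\ge1$ on $B(0,\Lambda)$ and $\operatorname{supp}\hat\chi\subseteq B(0,1/\Lambda)$. Write $\mathfrak SF$ for the square function.

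Let $2<p\le3$ and $r=(p/2)'\ge3$. By duality there is $V\ge0$, supported in $B(0,\Lambda)$ and with $\|V\|_r=1$, such that
\[
\|F\|_{L^p(B(0,\Lambda))}^2\le\int|\chi F|^2V\lesssim\int|\chi F|^2(V*\omega_1).
\]
Take $W$ from Proposition \ref{prop:majorant}, with radius $\Lambda^2$. Then $\|\chi W\|_r\lesssim(\log\Lambda)^3$. For $p=2$ take $W=1$ and $r=\infty$ instead. Theorem \ref{thm:weighted} and H\"older's inequality yield
\[
\|F\|_{L^p(B(0,\Lambda))}^2\lesssim\delta^{-2\eps}\big\||\chi|^{1/2}\,\mathfrak SF\big\|_p^2 .
\]
Raise this to the power $p/2$ and sum over a finitely overlapping cover of $\K^3$ by translates of $B(0,\Lambda)$.
\end{proof}

\section{Restriction estimates}\label{s:restriction}

\subsection{A Kakeya estimate and the local bound}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
We may assume that $B_R$ is centred at the origin. Let $\delta=1/R$, and let $\Lambda\ge R$ and $\chi$ be as in the preceding proof. Put $g=\mathfrak af$ and $F(x,t)=b(t/R)Eg(x,t)$. Here $b$ is a Schwartz function on $\K$ with $|b|\ge1$ on the unit ball and Fourier support in the unit ball. Then $\hat F$ is supported in $\mathcal N_\delta(\phi)$.

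Choose $V$ dual to $|Eg|^2$ on $B_R$, with $\|V\|_3=1$. Let $W$ be its majorant from Proposition \ref{prop:majorant}, with radius $C\Lambda^3$. As before,
\begin{equation}\label{eq:dual}
\|Eg\|_{L^3(B_R)}^2\lesssim R^{2\eps}\sum_{\theta\in\Theta_\delta}\|\chi F_\theta\|_W^2 .
\end{equation}
Let $v(\xi)=(-\nabla\phi(\xi),1)$ and
\[
\mathcal K(\xi)=1+\sup_{|y|\le\Lambda^2}\int_{|t|\le R}W(y+tv(\xi))\,dt .
\]
Fix $\xi_0\in\theta$. On $\theta$, the function $\phi$ differs by $O(1/R)$ from its tangent plane at $\xi_0$. Expanding the corresponding exponential in a power series and using Plancherel's theorem, we find for every $t_0$ that
\[
\int_{\K^2}\sup_{|t-t_0|\le R}\big|E(g1_\theta)(x-t\nabla\phi(\xi_0),t)\big|^2\,dx\lesssim\|g1_\theta\|_2^2 .
\]
By the decay of $b$ and $\chi$, it follows that $\|\chi F_\theta\|_W^2\lesssim\|g1_\theta\|_2^2\,\mathcal K(\xi_0)$. Since $\xi_0\in\theta$ was arbitrary and the overlap is bounded,
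\begin{equation}\label{eq:stein}
\sum_\theta\|\chi F_\theta\|_W^2\lesssim\int|g|^2\mathcal K\le\|f\|_{L^3(\mathfrak a\,d\xi)}^2\Big(\int_{\D^2}\mathcal K^3|\det D^2\phi|^\kappa\Big)^{\frac13}.
\end{equation}

It remains to show that the last integral is $O(R^{O(\eps)})$. Divide $\D^2$ into cubes of side comparable to $R^{-\eps}$. On each of them replace $\phi$ by a Taylor polynomial of bounded degree, with error $O(R^{-10})$ in $C^2$. This changes $\mathcal K$ by a bounded factor, because $W$ is essentially constant on unit balls. As $\mathcal K\lesssim R^\kappa$, the change in the determinant is negligible. So we may assume that $\phi$ is a polynomial.

Let $|y|\le\Lambda^2$, $\Lambda'=C\Lambda^2$ and $T=\Lambda^2R$. Consider the box with centre $y$ and vectors $\Lambda'e_1$, $\Lambda'e_2$, $\Lambda'Rv(\xi)$. It contains $t'v(\xi)$ for all $|t'|\le T$. Apply \eqref{eq:adm} with all three $g_a$ equal to the normalized indicator function of $\D/\Lambda'$. Their product selects a tube of width $1$ and length $R$, and we obtain
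\[
\mathcal K(\xi)\lesssim1+(\log R)\,T^\kappa\,W(t'v(\xi)),\qquad|t'|\le T .
\]
The map $(\xi,t')\mapsto t'v(\xi)$ has real Jacobian $|t'|^{2\kappa}|\det D^2\phi|^\kappa$. By B\'ezout's theorem it has bounded multiplicity where the Jacobian is non-zero. Averaging over $T/2\le|t'|\le T$ and changing variables gives
\[
\int\mathcal K^3|\det D^2\phi|^\kappa\,d\xi\lesssim1+(\log R)^3\int_{B(0,CT)}W^3\lesssim(\log R)^{12}.
\]
Together with \eqref{eq:dual} and \eqref{eq:stein}, this proves the theorem.
\end{proof}

\subsection{Removal of the loss}
We use Tao's argument \cite{Tao}, and include it because the surface has codimension two.

\begin{proof}[Proof of Theorem \ref{thm:complex}]
Theorem \ref{thm:affine}, applied on a slightly larger cube, gives $\|Eg\|_{L^3(B_r)}\lesssim r^\eps\|g\|_3$. Let $r$ be large, and suppose that $\hat G$ is supported within $1/r$ of the graph over $\D^2$. Slicing this neighbourhood into translates of the graph, we obtain
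\begin{equation}\label{eq:sliced}
\|G\|_{L^3(B_r)}\lesssim r^{\eps-4/3}\|\hat G\|_3 .
\end{equation}

Let $x_1,\dots,x_m$, with $m\le M$, be points separated by at least $(Mr)^3/2$. Put $b_i(x)=b((x-x_i)/r)$, where $b$ is a Schwartz function with $|b|\ge1$ on $B(0,3)$ and Fourier support in the unit ball. Let $T_ig$ be the Fourier transform of $b_iEg$. Then
\[
\max_i\|T_ig\|_\infty\lesssim r^2\|g\|_\infty,\qquad\sum_i\|T_ig\|_2^2\lesssim r^2\|g\|_2^2 .
\]
The first bound is immediate. The second follows from $TT^*$, after inserting a smooth cutoff equal to one on $\D^2$. The diagonal terms are $O(r^2)$ by Plancherel's theorem. The others are $O(r^6|x_i-x_j|^{-2})=O(1/M)$, because the Fourier transform of a smooth measure on the surface is $O(|x|^{-2})$.

Interpolation gives $\sum_i\|T_ig\|_3^3\lesssim r^4\|g\|_3^3$. With \eqref{eq:sliced} and the decay of $b$, this yields $\sum_i\|b_i^2Eg\|_3^3\lesssim r^{3\eps}\|g\|_3^3$. The functions $b_i^2Eg$ have bounded Fourier support. So every $1$-separated set $X$ satisfies
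\begin{equation}\label{eq:sparse}
\sum_i\ \sum_{x\in X\cap B(x_i,3r)}|Eg(x)|^3\lesssim r^{3\eps}\|g\|_3^3 .
\end{equation}

Now let $\#X=M\ge2$ and fix an integer $N$. Let $r_0$ be a large constant and $r_{j+1}=(Mr_j)^3$, and write $n_j(x)=\#(X\cap B(x,r_j))$. For each $x\in X$ there is $j<N$ with $n_{j+1}(x)\le M^{1/N}n_j(x)$. Sort the points according to $j$ and the dyadic size of $n_j(x)$, and choose a maximal $3r_j$-separated subset of each class. Each chosen point has at most $2M^{1/N}$ chosen points of its class within distance $r_{j+1}/2$. So $X$ is covered by $O(NM^{1/N}\log M)$ families of balls to which \eqref{eq:sparse} applies, with radii $r\lesssim_N M^{C_N}$. Taking $N$ large and then $\eps$ small, we find that for every $\alpha>0$,
\[
\sum_{x\in X}|Eg(x)|^3\lesssim_\alpha(\#X)^\alpha\|g\|_3^3 .
\]

Let $\|g\|_3=1$. Applying this to $1$-separated subsets of $\{|Eg|>\lambda\}$ shows that this set has measure $O(\lambda^{-3/(1-\alpha)})$. Since $\|Eg\|_\infty\lesssim1$, we conclude that $E:L^3\to L^q$ is bounded for all $q>3$. The stated range follows from H\"older's inequality and interpolation with the trivial bound $L^1\to L^\infty$.
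\end{proof}

\end{document}
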